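\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{say}[thm]{}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\p}{{\mathbb P}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\map}{\dashrightarrow}
\newcommand{\Bl}{\operatorname{Bl}}
\newcommand{\Rot}{\operatorname{Rot}}
\newcommand{\cp}{\C\p^2}
\newcommand{\cpb}{\overline{\C\p}{}^2}

\begin{document}

\title[The Nonprojective Nash Conjecture]{The Nonprojective Nash Conjecture\\ for Simply Connected 4--Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
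\maketitle
\tableofcontents

\section{Introduction}

Nash conjectured that every closed, connected, differentiable manifold is the set of real points of a rational variety \cite{Nash}. For smooth projective varieties this fails in every dimension $\geq 2$, by results of Comessatti \cite{Com}, Koll\'ar \cite{Kol98} and Viterbo (see \cite{Kha}).

The {\it nonprojective Nash conjecture} concerns dimensions $\geq 3$. It keeps smoothness and compactness but allows Moishezon manifolds, that is, smooth proper algebraic spaces. It was proved in dimension 3 by Koll\'ar \cite{Kol02}, building on \cite{BM}. In higher dimensions Mikhalkin \cite{Mik} showed that any two closed connected manifolds of the same dimension are related by blow ups and blow downs, but these are only differentiable operations. We know of no published counterpart of Koll\'ar's theorem in dimension $\geq 4$. The purpose of this paper is to settle the conjecture for simply connected 4--manifolds.

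\begin{thm}\label{main}
Let $M$ be a closed, simply connected, differentiable 4--manifold. Then there is a smooth, proper algebraic space $X$ over $\R$ such that
\begin{enumerate}
\item $X$ is birational to $\p^4$ over $\R$, and
\item $X(\R)$ is diffeomorphic to $M$.
\end{enumerate}
\end{thm}

\begin{rem}
The theorem applies to the K3 surface and to every smooth structure on a closed simply connected 4--manifold; see section 7.

The proof does not cover arbitrary fundamental groups or dimensions $\geq 5$. Nor does it decide for which $M$ one can take $X$ projective.
\end{rem}

\begin{defn}\label{model.defn}
A {\it space} is a separated algebraic space of finite type over $\R$. A closed subset or a divisor is {\it imaginary} if it has no real points. A birational map is an {\it $\R$-isomorphism} if it is an isomorphism between open subsets with imaginary complements.

Let $Q\subset \p^5$ be the quadric with $Q(\R)=S^4$. A {\it model} is a smooth irreducible space $X$ with compact $X(\R)$, together with an open embedding $Q\setminus B\subset X$ for some closed $B\subset Q$ of dimension $\leq 2$. We write $X^0:=Q\setminus B$, and we allow $B$ to be enlarged at any time.

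A prime divisor $E\subset X$ is {\it simple} if there is a subvariety $W\subset Q$ of dimension $\leq 2$ such that $X\map \Bl_WQ$ is a local isomorphism at the generic point of $E$ and maps $E$ to the exceptional divisor which dominates $W$. Simple divisors are disjoint from $X^0$.
\end{defn}

\begin{say}[Reduction to a contraction theorem]\label{red}
By Wall's theorem \cite{Wall} (see also \cite[Sec.\ 9.1]{GS}) there is a diffeomorphism
$$
M\ \#\ k\cp\ \#\ k\cpb\ \sim\ a\cp\ \#\ b\cpb
$$
for some $k,a,b$. Thus $M$ is obtained from the right hand side by blowing down disjoint 2--spheres of self-intersection $\pm1$. In section 5 we approximate these spheres by rational surfaces. The real blow up of such a sphere has exceptional set $\R\p^3$. The approximating surfaces may have isolated real points, and blowing these up produces more copies of $\R\p^3$. In this way (\ref{main}) is reduced in section 6 to the following.
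\end{say}

\begin{thm}\label{contr}
Let $X$ be a model, $E\subset X$ a simple divisor which is $\R$-isomorphic to $\p^3$, and $\Delta$ a sum of other simple divisors. Assume that $E(\R)$ is one-sided in $X(\R)$ and disjoint from $\Delta(\R)$. Then there is a model $X'$ with the following properties.
\begin{enumerate}
\item $X\map X'$ is a local isomorphism along $\Delta(\R)$, and the birational transform of $\Delta$ has no other real points.
\item $X'(\R)$ is diffeomorphic to the manifold obtained from $X(\R)$ by blowing down $E(\R)$ to a point. Near $\Delta(\R)$ the diffeomorphism is the one given by (1).
\end{enumerate}
\end{thm}

\begin{say}[The normal bundle problem]
As in \cite{Kol02}, we prepare for a contraction by modifications which do not change the real points. It is not hard to arrange that $E\cong\p^3$; see (\ref{change}). But every imaginary blow up inside $E$ makes the normal bundle more negative. We end up with $\cO(-n)$ for some uncontrolled $n$, and contracting $E$ gives a singular point.

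So we need a way to make a normal bundle more positive. This is done in section 3. A rational curve which crosses $E$ at a nonreal point $q$ allows us to add an arbitrary multiple of the exceptional divisor of $\Bl_qE$ to the normal bundle. This step need not preserve projectivity.

The gain is felt only by subvarieties of $E$ through $q$. In section 4 we factor the contraction of $\R\p^3$ into a contraction of lines and a contraction of planes. In both cases we twist the fibers by a birational diffeomorphism so that all the real fibers pass through a fixed finite set of nonreal points. Twisting maps of this kind were used on real surfaces in \cite{HM, KM}.
\end{say}

\begin{say}[Algebraic spaces]\label{facts}
Resolution and principalization hold for spaces, since they commute with \'etale morphisms \cite[Chap.\ 3]{Kol07}. We also use the following facts.

(1) A smooth irreducible space $X$ with compact $X(\R)$ is open in a smooth proper space with the same real points. Indeed, compactify by \cite{CLO} and resolve. Then $X(\R)$ is both closed and dense in the new real locus.

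(2) Let $F$ be a smooth divisor on a smooth space $X$ and $F\to Z$ a smooth proper morphism onto a smooth space. Assume that the geometric fibers are projective spaces on which $\cO_X(F)$ restricts to $\cO(-1)$. Then $X$ is the blow up of a smooth space along $Z$, with exceptional divisor $F\to Z$. See \cite[Sec.\ 6]{Art70} and \cite{Nak, FN}.

(3) Let $V$ be a dense open subset of an integral space $Y$. Every proper birational morphism to $Y$ which is an isomorphism over $V$ is dominated by the blow up of an ideal cosupported outside $V$. A composite of such blow ups is again one \cite[Sec.\ 5]{RG}.
\end{say}

\begin{say}[Differentiable blow downs]\label{top}
The real blow up of a manifold along a closed submanifold $Z$ of codimension $\geq2$ contains an exceptional hypersurface, which is a projective bundle over $Z$. By the uniqueness of tubular neighborhoods, the original manifold is determined up to diffeomorphism by the blown up manifold, the hypersurface and its bundle structure. By isotopy extension, the bundle structure matters only up to isotopy. Tubular neighborhoods and isotopy extensions can be chosen compatibly with a second hypersurface transversal to the first.
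\end{say}

\section{Modifications Away from the Real Points}

\begin{notation}\label{not}
In sections 2--4, $X$ is a model, $E\subset X$ is a simple divisor, and $\Delta$ is a sum of other simple divisors. All of these prime divisors have real points. If $E$ is smooth, $N_E$ denotes its normal bundle. Neither $X$ nor $E$ is assumed proper.

Given an $\R$-isomorphism $E\map E'$, we say that {\it $E$ can be replaced by $E'$} if it is induced by an $\R$-isomorphism of models $X\map X'$, where $E'$ is a closed divisor on $X'$. The birational transform of $\Delta$ is again denoted by $\Delta$.

After enlarging $B$, all our modifications take place outside $X^0$. So they transform models to models, and simple divisors stay simple unless they are removed or contracted.
\end{notation}

\begin{lem}\label{up}
Assume that $E$ is smooth. Let $\sigma:\bar E\to E$ be the blow up of an ideal $I$ with imaginary cosupport and $\hat E\subset \bar E$ a smooth open subset with imaginary complement. Then $E$ can be replaced by $\hat E$, with
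$$
N_{\hat E}\cong \sigma^*N_E\otimes I\cO_{\hat E}\qquad\mbox{and}\qquad \Delta|_{\hat E}\leq \sigma^*(\Delta|_E).
$$
In particular, we can change $N_E$ to $N_E(-G)$ for any effective imaginary divisor $G$. If $G\leq \Delta|_E$, this decreases $\Delta|_E$ by at least $G$.
\end{lem}

Proof. Blow up the subspace $V(I)\subset E$ in $X$. \'Etale locally $X=E\times\A^1_y$ and we blow up the ideal $(I,y)$. Near a point of $\bar E$ where $I\cO_{\bar E}=(g)$, the result is $\bar E\times \A^1$ with coordinate $y/g$. Thus the blow up is smooth along $\hat E$ and the normal bundle is as stated. Now remove $\bar E\setminus\hat E$ and the singular locus.

The birational transform of $\Delta$ is contained in its pull back. If $G\leq\Delta|_E$ then the local equations of $\Delta$ lie in $(I,y)$, so the pull back also contains the exceptional Cartier divisor. \qed

\begin{lem}\label{down}
Let $E'$ be smooth and quasi projective, and let $\pi:E\to E'$ be a composite of blow ups of smooth imaginary centers. Assume that the exceptional prime divisors are smooth at every stage, and let $D\subset E$ be their sum. Assume that
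$$
N_E\cong \pi^*L\,(G)
$$
for a line bundle $L$ and an imaginary divisor $G\geq D$. Then $E$ can be replaced by $E'$, with $N_{E'}\cong L$ and $\Delta|_{E'}\leq \pi_*(\Delta|_E)$.
\end{lem}

Proof. Write $\pi$ as $E=E_r\to\dots\to E_0=E'$, with irreducible centers $Z_i\subset E_{i-1}$ of codimension $\geq2$. Let $D_i$ denote the exceptional divisor over $Z_i$ and also its birational transforms.

By (\ref{up}) we may assume that $G=D$. Blow up $D_1,\dots,D_r$ in $X$, one after the other. This does not change $E$, and it gives the case $s=r$ of the following situation.
\begin{enumerate}
\item[$(*_s)$] $E_s$ is a divisor on a model $X_s$ and its normal bundle is the pull back of $L$. For each $i\leq s$ there is an imaginary prime divisor $F_i\subset X_s\setminus X^0$ such that $F_i|_{E_s}=D_i$, and a neighborhood of $D_i$ in $F_i$ retracts to $D_i$.
\end{enumerate}
Note that $F_i$ is smooth along $D_i$. We show how to pass from $(*_s)$ to $(*_{s-1})$.

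Let $f\cong\p^j$ be a geometric fiber of $D_s\to Z_s$. The normal bundle of $D_s$ in $F_s$ is the restriction of $N_{E_s}$, which is trivial on $f$. Hence $f$ has trivial normal bundle in $F_s$. The Hilbert space of $F_s$ \cite{Art69} is therefore smooth of dimension $\dim Z_s+1$ along $Z_s$, and its universal family is \'etale over $F_s$ along $D_s$. Let $\cU\to H$ be the universal family over a small irreducible neighborhood $H$ of $Z_s$. Then $\cU\to F_s$ is \'etale and all members of the family are projective spaces. By the rigidity lemma, $\cU\to F_s\to D_s\to Z_s$ descends to a retraction $H\to Z_s$.

We claim that $\cU\to F_s$ is an open embedding. It is enough to show that it is generically injective. The generic fiber of $H\to Z_s$ is a smooth irreducible curve with a rational point, so a general geometric fiber $H_z$ is connected. The members parametrized by $H_z$ are divisors in the fiber of $F_s$ over $z$. If $f_1,f_2$ are two of them, then $\cO(f_1)$ has the same degree on $f_2$ as on $f_1$, namely zero. Thus distinct members are disjoint, which proves the claim.

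Remove the imaginary closed set $F_s\setminus\cU$, which is disjoint from $E_s$. We have $\cO(F_s)|_f=\cO_{E_s}(D_s)|_f=\cO(-1)$, so by (\ref{facts}.2) we can contract $F_s$ to $H$. Call the result $X_{s-1}$. The image of $E_s$ is a divisor whose pull back is $E_s$, so it cuts out the smooth divisor $Z_s$ on $H$. Hence this image is smooth, and it is $E_{s-1}$. Its normal bundle pulls back to $N_{E_s}$, so it is the pull back of $L$.

For $i<s$ the image of $F_i$ restricts to $D_i$ on $E_{s-1}$, since this holds outside the codimension $\geq 2$ subset $Z_s$. In particular, the image is smooth along $D_i$. The fibers of $X_s\to X_{s-1}$ over $E_{s-1}$ lie in $E_s$, so the retraction descends by the rigidity lemma. This gives $(*_{s-1})$. The claim about $\Delta$ is also checked outside $Z_s$. \qed

\begin{prop}\label{change}
Assume that $E$ is $\R$-isomorphic to a smooth projective variety $E'$. Then $E$ can be replaced by $E'$, in such a way that $\Delta|_{E'}$ has no imaginary components.
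\end{prop}

Proof. By (\ref{facts}.1) and embedded resolution we may assume that $E$ is smooth and proper. Let $V$ be a common open subset of $E$ and $E'$ with imaginary complements. By (\ref{facts}.3) there is a blow up $E''\to E$, trivial over $V$, which maps to $E'$. By (\ref{facts}.3) and principalization there is a $\pi:\hat E\to E'$ as in (\ref{down}), trivial over $V$, which factors through $E''$. Since $\pi$ is the blow up of an ideal, $\hat E\to E''$ is the blow up of the pull back of that ideal. Thus $\hat E\to E$ is the blow up of an ideal with imaginary cosupport, and we can replace $E$ by $\hat E$ using (\ref{up}).

Write $N_{\hat E}\cong\pi^*L\,(G_0)$ where $G_0$ is $\pi$-exceptional. There is an effective imaginary divisor $H\subset E'$ containing $E'\setminus V$: take a sum of squares of equations of $E'\setminus V$. For $c\gg0$ we can apply (\ref{down}) with $L(-cH)$ and $G_0+c\pi^*H$. Finally, remove the imaginary part of $\Delta|_{E'}$ by (\ref{up}). \qed

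\section{Increasing the Normal Bundle}

We start with the auxiliary curves; compare \cite[5.3]{Kol02}.

\begin{lem}\label{conic}
There is a dense open subset $E^0\subset E\setminus\Delta$, independent of $B$, with the following property. For every $q\in E^0(\C)$ there is a curve $\p^1\cong C\subset X_{\C}$ such that
\begin{enumerate}
\item $C\setminus X^0=\{q\}$ and $C$ is transversal to $E$ at $q$,
\item the normal bundle of $C$ is ample, and
\item $C$ is real if $q$ is real, and $C\cap\bar C=\emptyset$ otherwise.
\end{enumerate}
In particular, $C$ is disjoint from $\Delta$.
\end{lem}

Proof. Near a general point $q\in E(\C)$ we can identify $X$ with $\Bl_WQ$. Then $q$ is given by a smooth point $w\in W$ and a normal direction at $w$. This direction is represented by a tangent line $\tau\subset\p^5$ with $\tau\cap Q=\{w\}$. These conditions define $E^0$. If $q$ is real, we take $\tau$ real.

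The planes containing $\tau$ form a $\p^3$, and every point of $Q\setminus\{w\}$ lies on exactly one of them. Since $\dim B\leq2$, a general such plane $\Pi$ cuts out a smooth conic which is disjoint from $B\setminus\{w\}$. Let $C$ be its birational transform. The conic has normal bundle $\cO(2)^3$ in $Q$. Vector fields which vanish along $W$ lift to $\Bl_WQ$, so the normal bundle of $C$ contains $\cO(1)^3$. This proves (1) and (2).

If $q$ is real, choose $\Pi$ real. Otherwise $\tau\neq\bar\tau$. The span of these two lines has codimension $\geq2$ in $\p^5$, so $\Pi\cap\bar\Pi=\tau\cap\bar\tau$ for $\Pi$ in a dense Euclidean open set. Then the two conjugate conics can meet only at $w$, where the blow up separates them since $q\neq\bar q$. \qed

\medskip

The next proof iterates the elementary transformation of a ruled divisor, which is described for threefolds in \cite[6.4]{Kol02}.

\begin{lem}\label{gain}
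Assume that $E$ is smooth. Let $P\subset E^0$ be a finite imaginary subset and $\beta:E'\to E$ its blow up, with exceptional divisor $e$. Then, for every $m\geq0$, we can replace $E$ by $E'$ with
$$
N_{E'}\cong\beta^*N_E\,(me)\qquad\mbox{and}\qquad \Delta|_{E'}=\beta^*(\Delta|_E).
$$
\end{lem}

Proof. Apply (\ref{conic}) to the conjugate pairs in $P(\C)$ one at a time, each time adding the resulting curves to $B$. We obtain pairwise disjoint curves which are permuted by conjugation. We describe the construction for one point $q$ and its curve $C$. The conjugate construction is performed simultaneously.

First we make the normal bundle $\bigoplus\cO(a_i)$ of $C$ trivial. Here $a_i\geq1$. At a point of $C\setminus\{q\}$ choose \'etale coordinates $t,x_1,x_2,x_3$ such that the $x_i$ vanish on $C$ and generate the summands of the conormal bundle. Take the weighted blow up with weights $(1,a_1,a_2,a_3)$. The birational transform of $C$ lies in the smooth chart with coordinates $t,\ x_i/t^{a_i}$, and its normal bundle is trivial. Remove the singular locus.

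Next blow up $C$. This blows up $q$ in $E$, with exceptional plane $e_q$, and it pulls back the normal bundle. The exceptional divisor $F=C\times\p^2$ satisfies the following.
\begin{enumerate}
\item[$(*)$] $F$ is a $\p^1$-bundle over $\p^2$, it meets $E'$ transversally in the section $e_q$, and $\cO(F)$ has degree 0 on the fibers.
\end{enumerate}

Assume that some divisor $F$ satisfies $(*)$. Every extension of line bundles on $\p^2$ splits, so $F$ has a section disjoint from $e_q$. Blow it up and let $F^+$ be the exceptional divisor. Now $\cO(F)$ has degree $-1$ on the fibers of $F$, and we contract $F$ by (\ref{facts}.2).

The divisors $E'$ and $F^+$ meet $F$ transversally in disjoint sections. So they map isomorphically onto their images, and these meet transversally along $e_q$. The images pull back to $E'+F$ and $F^++F$. Therefore $N_{E'}$ has been twisted by $e_q$, and the degree of $\cO(F^+)$ on the fibers of $F^+$ has gone up from $-1$ to $0$. Thus $F^+$ satisfies $(*)$ and we can repeat the step $m$ times. All of this takes place away from $\Delta$. \qed

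\begin{prop}\label{gain2}
Assume that $E$ is smooth and projective, and let $P\subset E^0$ be finite and imaginary. Let $\hat E$ be smooth and quasi projective, and let $\sigma:\hat E\to E$ be a morphism which is an $\R$-isomorphism. Assume that the subscheme $\Theta:=\sigma^{-1}(P)$ is a Cartier divisor.

Then there is a line bundle $L_0$ on $\hat E$ such that, for every $m\geq 0$, we can replace $E$ by $\hat E$ with
$$
N_{\hat E}\cong L_0(m\Theta)\qquad\mbox{and}\qquad\Delta|_{\hat E}\leq\sigma^*(\Delta|_E).
$$
\end{prop}

Proof. The morphism $\sigma$ factors through $E'=\Bl_PE$. Choose a projective variety $\bar E\supset\hat E$ which maps to $E'$. The map is an isomorphism over the real points and $E'$ is smooth, so it is the blow up of an ideal $I$ with imaginary cosupport \cite[Ex.\ II.7.11.c]{Har}. Apply (\ref{gain}) and then (\ref{up}). We get $L_0=\sigma^*N_E\otimes I\cO_{\hat E}$. \qed

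\begin{rem}\label{move}
Assume that a connected real algebraic group acts on $E$ and that $P$ lies in an open complex orbit. Then we can achieve $P\subset E^0$ by composing $\sigma$ with a general real element near the identity. This changes the map on real points by an isotopy.
\end{rem}

\section{Contracting Divisors}

For a polynomial $h$ in real coordinates, $\bar h$ is obtained by conjugating the coefficients.

\begin{prop}\label{lines}
Let $p\in\R\p^3$ and let $\Sigma\subset\Bl_p\p^3$ be the exceptional plane. Assume that $E$ is $\R$-isomorphic to $\Bl_p\p^3$ and that $\Delta|_E=\Sigma$ near the real points. Assume also that the normal bundle of $E(\R)$ is nontrivial on the fibers of the projection $E(\R)\to\R\p^2$.

Let $U\subset\p^2$ be the complement of the conic $(x_1^2+x_2^2+x_3^2=0)$ and $E_U\subset\Bl_p\p^3$ its preimage. Then $E$ can be replaced by $E_U$, in such a way that
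\begin{enumerate}
\item $N_{E_U}$ has degree $-1$ on the fibers of $E_U\to U$,
\item $\Delta|_{E_U}=\Sigma\cap E_U$, and
\item the induced diffeomorphism of $(\Bl_p\p^3)(\R)$ is isotopic to the identity through diffeomorphisms which preserve $\Sigma(\R)$.
\end{enumerate}
\end{prop}

Proof. By (\ref{change}) we may assume that $E=\Bl_p\p^3$ and $\Delta|_E=\Sigma$. Use coordinates $(x:t)$ where $x=(x_1,x_2,x_3)$ and $p=(0:1)$. Put $|x|^2=\sum x_i^2$ and $\rho=|x|^2/t^2$. Choose $s_1,s_2\in\C$ such that $s_1,\bar s_1,s_2,\bar s_2$ are distinct, and set
$$
h_j=|x|^2-s_jt^2,\qquad c_j(\rho)=\bar h_j/h_j=(\rho-\bar s_j)/(\rho-s_j).
$$
On $E_U$ the four divisors $(h_j=0)$, $(\bar h_j=0)$ are \'etale of degree 2 over $U$. They are disjoint from each other and from $\Sigma$. Their sum $H$ is imaginary.

{\it The twist.} A nonzero isotropic linear form $\lambda$ on $\C^3$ is a multiple of $y_1+iy_2$ in suitable real orthonormal coordinates $y_1,y_2,y_3$. It has a unique zero in $\R\p^2$. Let $\Rot_\lambda(c)\in SO(3,\C)$ multiply the coordinates $\lambda,\bar\lambda,y_3$ by $c,c^{-1},1$. This is a real rotation if $|c|=1$.

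Choose isotropic forms $\lambda_1,\lambda_2$ with different real zeros. Set
$$
\lambda'=\lambda_2\circ\Rot_{\lambda_1}(c_1(s_2))^{-1},\qquad
\Phi(\rho)=\Rot_{\lambda'}(c_2(\rho))\circ\Rot_{\lambda_1}(c_1(\rho)).
$$
Then $\psi(x:t):=(\Phi(\rho)x:t)$ is defined over $\R$. It preserves $|x|^2$ and $\rho$, and it is an automorphism of $E_U\setminus H$ preserving $\Sigma$. The argument of $h_j$ is a well defined smooth function on $E(\R)$. So we can shrink both angles of rotation to zero, and $\psi$ satisfies (3).

Along $(h_j=0)$ we can set $t=1$. By the choice of $\lambda'$,
$$
\psi=(\lambda_jv_j+h_jr_j:h_j),
$$
where $v_j\neq0$ is a constant isotropic vector and $r_j$ is regular. Let $\pi:\hat E\to E_U$ be the blow up of the disjoint smooth curves $(\lambda_j=h_j=0)$ and of their conjugates, with exceptional divisor $D$. The formula shows that $\sigma:=\psi\circ\pi:\hat E\to E$ is a morphism.

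Let $P$ consist of the points $(v_j:0)$ and their conjugates. They do not lie in $E_U$, so their preimages lie over $H$. The same formula now shows that $\Theta=\sigma^{-1}(P)$ is the birational transform of $H$, as a scheme. That is,
$$
\Theta=\pi^*H-D.
$$
By (\ref{gain2}) and (\ref{move}) we can replace $E$ by $\hat E$ with normal bundle $L_0(m\Theta)$.

{\it Degree count.} Consider the divisor
$$
R=(\lambda_2\bar\lambda_2h_1\bar h_1+\lambda_1\bar\lambda_1h_2\bar h_2=0)\subset E_U,
$$
where the $\lambda_j$ are viewed as linear forms on the base $\p^2$. It is imaginary, since $\lambda_1$ and $\lambda_2$ have no common real zero. It contains all four centers of $\pi$, so $R':=\pi^*R-D$ is effective and imaginary. We have
$$
\Theta\sim R'+\pi^*(H-R),
$$
and $H-R$ has degree $8-4=4$ on the fibers of $E_U\to U$.

Write $L_0=\pi^*L_1\,(G_0)$ where $G_0$ is $\pi$-exceptional, and fix $c$ such that $G_0+c\pi^*H\geq D$. Then
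$$
L_0(m\Theta)\cong\pi^*\bigl(L_1(-cH+m(H-R))\bigr)\,(G_0+c\pi^*H+mR').
$$
By (\ref{down}) we can replace $\hat E$ by $E_U$. For $m\gg0$ the normal bundle has positive degree on the fibers. This degree is odd, by the assumption on the real normal bundle. We reduce it to $-1$ by applying (\ref{up}) to a multiple of the imaginary divisor $(|x|^2+t^2=0)$.

The inequalities for $\Delta$ give $\Delta|_{E_U}\leq\Sigma\cap E_U$. Equality holds since it holds near the real points. \qed

\begin{prop}\label{planes}
Assume that $E$ is $\R$-isomorphic to $\p^2\times\p^1$ and that $\Delta(\R)\cap E(\R)=\emptyset$. Assume also that the normal bundle of $E(\R)$ is nontrivial on the fibers of $E(\R)\to\R\p^1$.

Let $U\subset\p^1$ be the complement of a conjugate point pair. Then $E$ can be replaced by $\p^2\times U$, in such a way that
\begin{enumerate}
\item the normal bundle restricts to $\cO(-1)$ on the fibers $\p^2$,
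\item $\Delta$ is disjoint from $\p^2\times U$, and
\item the induced diffeomorphism of $\R\p^2\times\R\p^1$ is isotopic to the identity.
\end{enumerate}
\end{prop}

Proof. By (\ref{change}) we may assume that $E=\p^2\times\p^1$ and $\Delta\cap E=\emptyset$. The latter condition is preserved by all the steps below.

On $\p^1$ choose a complex coordinate $w$ such that $\R\p^1=(|w|=1)$ and $U=(w\neq0,\infty)$. On $\p^2$ take real coordinates $x,y,t$ and put $u=x+iy$, $v=x-iy$. In the coordinates $(u:v:t)$ let $q=(1:0:0)$, so $\bar q=(0:1:0)$. Set
$$
g=2uv+2t^2+v^2,\qquad h=uv+it^2.
$$
These have no real zeros, and their arguments are well defined smooth functions on $\R\p^2$. Moreover $g(q)=0$ and $\bar g(q)\neq0$.

{\it The first twist.} Let $s_1:S_1\to\p^2$ be the blow up of $q,\bar q$ and of the four points $(g=\bar g=0)$. Let $R$ be the exceptional curve over these four points. Then
$$
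\sigma:S_1\times U\to E,\qquad (z,w)\mapsto\bigl(s_1(z),\ w\,(g/\bar g)(z)\bigr)
$$
is a morphism and an $\R$-isomorphism. Set $P=\{(q,0),(\bar q,\infty)\}$. Since $g(q)=0$, the subscheme $\sigma^{-1}(P)$ is the divisor $\Theta\times U$, where $\Theta=s_1^{-1}\{q,\bar q\}$. By (\ref{gain2}) and (\ref{move}) we can replace $E$ by $S_1\times U$ with normal bundle $L_0(m\Theta\times U)$.

{\it The second twist.} For $k\geq1$ let
$$
T_k(u:v:t)=\bigl(uh^{2k}:v\bar h^{2k}:t(h\bar h)^k\bigr).
$$
This is the rotation by $(h/\bar h)^k$. It is defined over $\R$ and it is an automorphism of $\p^2\setminus(h\bar h=0)$. It has degree $4k+1$, and its only base points are $q$ and $\bar q$.

Resolve $T_k$ by blowing up $S_1$ over $q$ and $\bar q$. We get $s:S\to\p^2$ and a birational morphism $\pi=T_k\circ s:S\to\p^2$. The reduced exceptional divisor $D$ of $\pi$ satisfies
$$
D\leq R+s^*(h\bar h=0).
$$
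The point is that the right hand side has bounded degree, while the degree of $T_k$ grows. By (\ref{up}) we replace $S_1\times U$ by $S\times U$.

{\it Degree count.} Every line bundle on $S\times U$ is an exterior product, and we ignore the factor coming from $U$. Let $\ell$ be the class of $s^*\cO(1)$, and write $\Theta$ also for its pull back to $S$. Then
$$
N_{S\times U}\otimes\pi^*\cO(1)\ \sim\ (a+4k+1)\ell+R'+G_k+m\Theta .
$$
Here $R'$ is supported on $R$, and neither $R'$ nor the integer $a$ depends on $k$ or $m$. The divisor $G_k$ is supported on $\Theta$ and does not depend on $m$. The assumption on the real normal bundle says that $a$ is odd.

First choose $b$ such that $R'+b\,s^*(g\bar g=0)\geq R$. Next choose $k$ such that
$$
a+4k+1=4b+4+2n\quad\mbox{for some } n\geq0.
$$
Finally choose $m$ such that $G_k+m\Theta\geq0$. The above class is then represented by
$$
G=R'+s^*\bigl((g\bar g)^b\,h\bar h\,(uv+t^2)^n=0\bigr)+G_k+m\Theta,
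$$
which is imaginary and $\geq D$. Applying (\ref{down}) to $\pi\times{\rm id}_U$ gives (1).

On real points both twists are rotations through smooth angle functions. This gives (3). \qed

\begin{say}[Proof of (\ref{contr})]
Imaginary components of $\Delta$, if any, can first be removed from $X$. Choose a real point $p\in E^0$ and a real curve $C$ through it as in (\ref{conic}). Let $X_1\to X$ be the blow up of $C$, with exceptional divisor $F$, and let $E_1\cong\Bl_pE$ be the birational transform of $E$. Both divisors are simple and $F\cap E_1=\Sigma$.

After a twist by a line bundle, the normal bundle of $C$ is a sum of line bundles whose total degree is even. It is then trivial on $C(\R)$, hence algebraically trivial near $C(\R)$ \cite[Sec.\ 12.3]{BCR}. So the $\p^2$-bundle $F$ is $\R$-isomorphic to $\p^2\times\p^1$.

Let $M'$ be the manifold obtained by blowing down $E(\R)$ to a point $y$. We use a tubular neighborhood which meets $C(\R)$ in a fiber. Then $C(\R)$ is the transform of a smooth circle $\gamma\subset M'$ through $y$. Blowing up $y$ and then $\gamma$ is the same as blowing up $\gamma$ and then the fiber $\R\p^2$ over $y$. Thus we have differentiable blow downs
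$$
X_1(\R)\to\Bl_\gamma M'\to M'.
$$
The first contracts $E_1(\R)$ to $\R\p^2$ and embeds $F(\R)$. The second contracts $F(\R)$ to $\gamma$.

Apply (\ref{lines}) to $E_1$, with $\Delta+F$ in place of $\Delta$, and contract the resulting $\p^1$-bundle by (\ref{facts}.2). We obtain a model $X_2$. The divisor $\Delta+F$ meets the contracted divisor transversally in a section, so the contraction embeds it. By (\ref{lines}.3) and (\ref{top}) there is a diffeomorphism $X_2(\R)\sim\Bl_\gamma M'$ which maps $F(\R)$ to the exceptional hypersurface and respects the bundle structures up to isotopy.

Now apply (\ref{planes}) to $F\subset X_2$ and contract the resulting $\p^2$-bundle. We obtain a model $X'$, and $X'(\R)\sim M'$ by (\ref{planes}.3) and (\ref{top}).

Both contracted divisors are disjoint from $\Delta$, all the other steps are $\R$-isomorphisms, and the isotopies can be supported away from $\Delta(\R)$. This gives the assertions about $\Delta$. \qed
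\end{say}

\section{Approximation of Spheres}

\begin{say}[The starting model]\label{start}
Write $S^4=\R^4\cup\{\infty\}$ and choose distinct points $p_1,\dots,p_{a+b}\in\R^4$. For each $j$ choose a real affine isomorphism $z_j:\R^4\to\C^2$ with $z_j(p_j)=0$. Let $M^+$ be the complex blow up of $S^4$ at the points $p_j$ in the charts $z_j$. With a suitable choice of orientations, $M^+\sim a\cp\#b\cpb$.

The equations $z_j=0$ define a plane $\Pi_j\subset\p^4_\C$ with $\Pi_j\cap\bar\Pi_j=\{p_j\}$. Thus $p_j$ is its only real point. We choose the data generally, so that any other two of the planes $\Pi_j,\bar\Pi_j$ meet in a single point. These intersection points are not real.

Stereographic projection gives an $\R$-isomorphism $\Bl_\infty Q\to\p^4$. On $\Bl_\infty Q$ blow up the product of the ideals of the birational transforms of all the planes, and remove the singular locus. Call the result $Y$. Over a neighborhood of $p_j$ it is $\Bl_0\A^2\times\Bl_0\A^2$, with coordinates $z_j$ and $\bar z_j$, and conjugation exchanges the two factors. Near all other real points nothing has changed.

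Hence $Y$ is a model and $Y(\R)$ is the real blow up of $M^+$ at $\infty$. Let $E_\infty\subset Y$ be the divisor over $\infty$.
\end{say}

\begin{prop}\label{approx}
Let $S$ be a disjoint union of copies of the quadric surface $(x_1^2+x_2^2+x_3^2=x_0^2)$ and $\tilde f:S(\R)\to M^+\setminus\{\infty\}$ a smooth embedding. Then there is a real rational map $\tilde\phi:S\map Y$, with closed image $T$, such that the following hold.
\begin{enumerate}
\item $\tilde\phi$ is regular along $S(\R)$, and there it is an embedding into $M^+\setminus\{\infty\}$ isotopic to $\tilde f$.
\item $\tilde\phi$ maps a Zariski neighborhood of $S(\R)$ isomorphically onto an open subset of $T$.
\item $T$ has only finitely many other real points. They lie over $\R^4\setminus\{p_1,\dots,p_{a+b}\}$, and at each of them $T$ consists of two conjugate smooth branches meeting transversally.
\end{enumerate}
\end{prop}

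Proof. Let $f:S(\R)\to\R^4$ be the composite of $\tilde f$ with the blow down. Through every $x\in S(\R)$ there pass two conjugate lines of $S_\C$, and $x$ is their only real point. A local equation of either line is a complex coordinate on $S(\R)$ near $x$, and the two lines give opposite orientations.

After an isotopy, $\tilde f$ is transversal to the exceptional spheres of $M^+$, and near each intersection point its image is a fiber of the normal bundle. After a further isotopy we may assume the following. If $f(x)=p_j$ then near $x$
$$
z_j\circ f=\xi\cdot v,
$$
where $0\neq v\in\C^2$ is constant and $\xi$ is a local equation of one of the two lines through $x$. Attach the plane $\Pi_j$ to this line and $\bar\Pi_j$ to its conjugate. We obtain finitely many {\it marked lines}. At most two of them pass through any point.

{\it Linear conditions.} Let $\cF\subset\cO_S^5$ be the sheaf of sections which, along every marked line, take values in the cone over the attached plane. It is defined over $\R$. Any two subspaces of $\C^5$ are coordinate subspaces in a common basis, so $\cF$ is locally free.

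Consider a point where two marked lines $(\xi=0)$ and $(\xi'=0)$ with planes $\Pi_j$ and $\bar\Pi_j$ cross. We call such a point {\it special}; it may be real or not. Use the equation of the hyperplane at infinity, $z_j$ and $\bar z_j$ as homogeneous coordinates. The sections of $\cF$ near a special point are then
$$
(\alpha,\ \xi\beta,\ \xi'\beta')\quad\mbox{with } \alpha\in\cO_S,\ \ \beta,\beta'\in\cO_S^2.
$$
If $\alpha,\beta,\beta'$ are all nonzero at the point, the corresponding map to $\p^4$ lifts to a morphism to $Y$ there. The point goes to $([\beta],[\beta'])$ in the fiber $\p^1\times\p^1$ over $p_j$. The lift depends smoothly on $\alpha,\beta,\beta'$.

By construction, $(1,f)$ is a smooth real section of $\cF$ over $S(\R)$, and its lift is $\tilde f$. The surface $(x_0\neq0)$ is affine and contains $S(\R)$. By the Weierstrass theorem, $(1,f)$ can be $C^1$-approximated by sections $\phi/x_0^d$, where $\phi$ lies in the real vector space $V=H^0(S,\cF(d))$. Thus, for $d\gg0$, all $\phi$ in a nonempty open subset $V_0\subset V$ have lifts $\tilde\phi$ which satisfy (1) and meet the exceptional spheres only at the real special points.

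{\it General position.} Take $d$ so large that $V_\C$ surjects onto the sum of the fibers of $\cF(d)$ at any four distinct points. Then the value of $\phi\in V$ at a nonreal point $y$ can be prescribed arbitrarily, and independently of its value at any $y'\neq y,\bar y$. Let $S^*\subset S(\C)$ be the set of nonreal points outside the marked lines. We claim that a general $\phi\in V_0$ has the following properties. All dimensions below are real.

(a) {\it $\phi$ defines a morphism $S\to\p^4$.} At a nonreal point, vanishing in $\C^5$ imposes 10 conditions on $S^*$, 6 conditions on a single marked line, and at least 2 at a crossing of two lines. These sets have dimensions 4, 2 and 0.

(b) {\it If a nonreal point of a marked line has real image in $\p^4$, then it is special. At a nonreal special point $\tilde\phi$ is regular and its value is not real.} Indeed, the only real point of $\Pi_j$ has codimension 4 in $\Pi_j$. A crossing of lines with distinct, nonconjugate planes maps to a nonreal point. At a nonreal special point the values of $\beta$ and $\beta'$ are arbitrary.

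(c) {\it On $S^*$ the map $\phi$ is transversal to $\R\p^4$, and it avoids the $p_j$ and the real hyperplane at infinity.} The first part follows from Sard's theorem. The sets to be avoided have codimension $\geq5$.

(d) {\it If $y\in S^*$ and $\phi(y)$ is real, then $\phi^{-1}(\phi(y))=\{y,\bar y\}$.} A further preimage in $S^*$ imposes $4+8$ conditions on 8 parameters. A real, nonspecial preimage imposes 8 conditions on 6 parameters. The remaining points are excluded by (b) and (c).

Thus $\tilde\phi$ is regular at every point which $\phi$ maps to $\R\p^4$. Over a neighborhood of $\R\p^4$ it is therefore a proper morphism with image $T$. By (b) and (d), a point of $\tilde\phi(S(\R))$ has only one complex preimage, and $\tilde\phi$ is an immersion there. This proves (2).

All other real points of $T$ come from points $y\in S^*$. By (c) these form a semialgebraic set of dimension 0, hence a finite set. Transversality to $\R\p^4$ means that $d\phi$ is injective at $y$ and that its image contains no nonzero real vector. So this image meets its conjugate only in 0. Together with (d) this proves (3). \qed

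\section{Proof of the Main Theorem}

\begin{lem}\label{hopf}
Let $S$ be the quadric surface with $S(\R)=S^2$ and let $N$ be a real algebraic vector bundle of rank 2 on a Zariski neighborhood of $S(\R)$. Assume that its Euler number on $S(\R)$ is $\pm1$. Then $\p(N)$ is $\R$-isomorphic to $\p^3$.
\end{lem}

Proof. Conjugation exchanges the factors of $S_\C=\p^1\times\p^1$, so $N_0=\cO(-1,0)+\cO(0,-1)$ has a real structure. Its real points form the tautological bundle on $\C\p^1$. Moreover, $\p(N_0)$ is the blow up of $\p^3$ along two conjugate skew lines.

The bundles $N$ and $N_0$ are isomorphic as smooth bundles on $S(\R)$. Approximating an isomorphism by a regular one \cite[Sec.\ 12.3]{BCR}, we see that they are algebraically isomorphic near $S(\R)$. \qed

\begin{say}[Proof of (\ref{main})]
By (\ref{red}), $M$ is obtained from some $M^+$ as in (\ref{start}) by blowing down disjoint spheres of self-intersection $\pm1$. We may assume that they avoid $\infty$. Let $T\subset Y$ be the surface given by (\ref{approx}).

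Blow up the isolated real points of $T$. The tangent planes of the two branches contain no real directions, so the real points of the birational transform $T'$ are exactly the spheres. Remove the imaginary set ${\rm Sing}\,T'$ from the ambient space and blow up $T'$.

We obtain a model $X$ with three kinds of simple divisors: $E_\infty$, the divisors over the isolated points, and the divisors over the components of $T'$. Their real loci are disjoint and one-sided. Each of them is $\R$-isomorphic to $\p^3$; for the third kind this is (\ref{hopf}).

The complement of tubular neighborhoods of these copies of $\R\p^3$ in $X(\R)$ is $M$ minus a disjoint union of balls. Every diffeomorphism of $S^3$ extends to the 4--ball \cite{Cerf}, so blowing all of them down gives $M$.

Apply (\ref{contr}) to these divisors one at a time, taking $\Delta$ to be the sum of the remaining ones. By (\ref{contr}.1) the hypotheses continue to hold after each step. We end with a model whose real locus is diffeomorphic to $M$, and we compactify it by (\ref{facts}.1). It is birational over $\R$ to $Q$, hence to $\p^4$. \qed
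\end{say}

\section{Examples}

\begin{exmp}
Let $M$ be the K3 surface. It is the real locus of the Weil restriction of a complex quartic surface, which has Kodaira dimension 0. By (\ref{main}) it is also the real locus of a rational Moishezon fourfold. Thus such a real locus can be a spin manifold with nonzero $\hat A$-genus, and it need not carry a metric of positive scalar curvature. The theorem applies equally to every simply connected complex surface of general type.
\end{exmp}

\begin{exmp}
The Dolgachev surfaces give infinitely many smooth structures on $\cp\#9\cpb$ (see \cite[Sec.\ 3.3]{GS}). So there are infinitely many rational Moishezon fourfolds whose real loci are homeomorphic but pairwise not diffeomorphic. If an exotic 4--sphere exists, it is such a real locus as well.
\end{exmp}

\end{document}
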